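\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\vep}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Diff}{\operatorname{Diff}^1(M)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}

\title[Sensitivity for generic diffeomorphisms]{On sensitivity to initial conditions and dense expansiveness for $C^1$-generic diffeomorphisms}
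\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rocha and Varandas proved that, for a structurally stable diffeomorphism, sensitivity to initial conditions and dense expansiveness are both equivalent to the absence of orbits running from a source to a sink. We prove these equivalences for $C^1$-generic diffeomorphisms of any closed manifold, with no hyperbolicity assumption and no bound on the number of sinks or sources. We also prove them for every Axiom A diffeomorphism, in which case the dense set of expansiveness can be chosen invariant. In both classes, a diffeomorphism with discrete $C^0$-centralizer is densely expansive.
\end{abstract}

\maketitle

\section{Introduction}

Expansiveness is a rare property among diffeomorphisms: by a theorem of Ma\~n\'e \cite{Ma75}, the only structurally stable ones that have it are Anosov. Sensitivity to initial conditions asks for much less, namely that every open set reaches a definite size, in the future or in the past. There is an evident obstruction to it. If an orbit runs from a periodic source to a periodic sink, then a small ball around one of its points stays small forever.

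Rocha and Varandas \cite[Theorem 1]{RV} showed that for structurally stable diffeomorphisms this is the only obstruction, and that in its absence the dynamics is expansive on a dense set. Earlier, Artigue \cite[Theorem 5.17]{Ar} had proved sensitivity for $\Omega$-stable diffeomorphisms that have no sinks or no sources. Both arguments use a finite spectral decomposition and invariant manifolds of uniform size.

Here we remove hyperbolicity, and prove that the theorem of Rocha and Varandas holds on a residual subset of the whole space of $C^1$-diffeomorphisms (Theorem~\ref{thm:A}). On surfaces this would also follow from the density of hyperbolicity recently announced in \cite{Ann}, which we do not use. In higher dimensions hyperbolicity is not dense, and generic diffeomorphisms may have infinitely many sinks and sources, as well as Lyapunov stable classes without periodic orbits (see \cite{BDV}). The point of the theorem is that, even then, a single constant of sensitivity serves for all open sets.

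The proof starts from an open set whose iterates are all small, and produces by perturbation a source and a sink whose basins meet. We first need the open set to intersect the stable manifold of a periodic orbit. Far from homoclinic tangencies this follows from the work of Yang \cite{Ya}. In general it requires a form of the asymptotic closing discussed in \cite[Question 4.12]{Cr}. Having no published reference for this auxiliary step, we prove it in full. Next, a volume estimate in the spirit of \cite{AD} shows that the periodic orbit has almost no volume expansion along its last dominated bundle. Finally, we turn this orbit into a sink that still attracts a point of the open set, and do the same in the past. For this we combine theorems of Bochi and Bonatti \cite{BB} and of Gourmelon \cite{Go16}, as Potrie \cite{Po} did for Lyapunov stable homoclinic classes.

Section~\ref{sec:prelim} contains definitions and the perturbation results that we quote, and Section~\ref{sec:main} the main statements. Axiom A diffeomorphisms are treated in Section~\ref{sec:dense}. The auxiliary closing argument occupies Section~\ref{sec:closing}, and Theorem~\ref{thm:A} is proved in Section~\ref{sec:generic}. We end with examples.

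\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is a closed Riemannian manifold of dimension $m\ge1$ with distance $d$, and $B(p,s)$ is a closed ball. The $C^1$-distance compares diffeomorphisms and their inverses. We identify nearby tangent spaces by parallel transport and write $p+v$ for $\exp_p v$. Sinks and sources are hyperbolic periodic orbits.

\subsubsection*{Sensitivity and dense expansiveness}
A homeomorphism $f$ of $M$ is \emph{sensitive to initial conditions} if, for some $\vep>0$, every non-empty open set $U$ satisfies $\diam f^n(U)>\vep$ for some $n\in\Z$. Up to halving $\vep$, this is the definition in \cite{RV}. If one can always take $n\ge0$, then $f$ is \emph{forward sensitive}. A set $D$ is a \emph{set of expansiveness} if there is $\vep>0$ with $\sup_{n\in\Z}d(f^nx,f^ny)>\vep$ for all distinct $x,y\in D$. If some dense set has this property, $f$ is \emph{densely expansive}.

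We use Mycielski's theorem \cite{My}: for every residual set $\mathcal R\subset M\times M$ there is a set $D\subset M$, uncountable in each non-empty open set, such that $(x,y)\in\mathcal R$ for all distinct $x,y\in D$.

\subsubsection*{Dominated splittings}
An invariant splitting $E\oplus F$ of constant dimensions is \emph{dominated} if there is $l\geq1$ with $|Df^lu|\le\frac12|Df^lv|$ for all unit vectors $u\in E$, $v\in F$ at the same point. We allow one of the bundles to be zero. A dominated splitting is continuous, and extends to the closure of its base and to nearby invariant sets. Every compact invariant set has a finest dominated splitting \cite[Appendix B]{BDV}. In an adapted metric \cite{Go07}, domination, and uniform expansion when present, hold after one iterate.

\subsubsection*{Perturbation lemmas}
Given $N\ge1$ and $\Gamma>1$, a \emph{tower} for $f$ is a family of pairwise disjoint sets $B,f(B),\dots,f^N(B)$, where $B=B(p,\Gamma s)$. Its \emph{core} is $B(p,s)$.

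\begin{theorem}[Hayashi \cite{Ha}, Bonatti--Crovisier \cite{BC}]\label{thm:connect}
Given $f\in\Diff$ and $\zeta>0$, there are $N$, $\Gamma$ and $r_0>0$ with the following property. Consider finitely many disjoint towers with cores of radius at most $r_0$, and a diffeomorphism $h$ equal to $f$ on them. Let $p_0,\dots,p_l$ be a sequence with endpoints outside the towers such that, for each $j$, either $p_{j+1}=h(p_j)$ or both $p_{j+1}$ and $h(p_j)$ lie in one core. Then $p_l$ is a forward iterate of $p_0$ under a diffeomorphism that equals $h$ off the towers and is $\zeta$-close to $f$ on them.
\end{theorem}

This is the theorem on perturbation boxes \cite[Th\'eor\`eme 2.1]{BC}, applied to one tower after another. Indeed, finitely many of its charts cover $M$, so for large $\Gamma$ each ball $B$ contains a tiled cube whose central tile contains the core.

A \emph{$\zeta$-path} over a periodic orbit $\gamma$ is a continuous path of linear cocycles over $\gamma$ that starts at $Df$ and stays at distance less than $\zeta$ from it, inverses included.

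\begin{theorem}[Bochi--Bonatti {\cite[Theorem 2 and Section 4]{BB}}]\label{thm:BB}
Let $\gamma_n$ be periodic orbits with periods tending to infinity, converging to $\Lambda$ in the Hausdorff topology. Let $q$ be the dimension of the last bundle of the finest dominated splitting of $\Lambda$. Given $\zeta>0$, the following holds for large $n$. Let $\lambda_1\le\dots\le\lambda_m$ be the Lyapunov exponents of $\gamma_n$. Suppose that $\lambda'_1\le\dots\le\lambda'_m$ has the same sum, that $\lambda'_i=\lambda_i$ for $i\le m-q$, and that $\sum_{i\le j}\lambda'_i\ge\sum_{i\le j}\lambda_i$ for all $j$. Then some $\zeta$-path over $\gamma_n$ ends at a cocycle with exponents $\lambda_i'$. If neither list contains $0$ and both have the same number of negative terms, the path can be chosen to consist of hyperbolic cocycles.
\end{theorem}

A cocycle over $\gamma$ has an \emph{$i$-strong stable direction} if its eigenvalues at the period, ordered by modulus, satisfy $|\mu_i|<\min\{1,|\mu_{i+1}|\}$.

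\begin{theorem}[Gourmelon {\cite[Theorems 1 and 2]{Go16}}]\label{thm:G}
The endpoint of a $\zeta$-path over $\gamma$ is the derivative of a $\zeta$-perturbation $g$ of $f$ that equals $f$ on $\gamma$ and outside an arbitrarily small neighborhood of $\gamma$. If the path has an $i$-strong stable direction at all times, then $g$ can be chosen so that a given point of the $i$-strong stable manifold of $\gamma$ remains in it.
\end{theorem}

\section{Statement of the main results}\label{sec:main}

\subsection*{Sensitivity and expansiveness}

\begin{maintheorem}\label{thm:A}
There is a residual set $\cG\subset\Diff$ such that, for every $f\in\cG$, the following are equivalent:
\begin{enumerate}
\item no basin of a sink meets the basin of a source;
\item $f$ is densely expansive;
\item $f$ is sensitive to initial conditions.
\end{enumerate}
When they hold, $f$ has a set of expansiveness that is uncountable in every non-empty open set.
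\end{maintheorem}

When all periodic orbits are hyperbolic, the trivial attractors and repellers of \cite{RV} are exactly the sinks and sources, so these are the three conditions considered there. The set of expansiveness built in \cite{RV} is countable and, as its authors point out, not invariant. The next result improves on this, and needs neither transversality nor the absence of cycles.

\begin{maintheorem}\label{thm:B}
Conditions {\rm(1)--(3)} are equivalent for every Axiom A diffeomorphism. When they hold, there is an invariant set of expansiveness that is uncountable in every non-empty open set.
\end{maintheorem}

We do not know whether $\cG$ can be taken open and dense, nor whether the set of expansiveness in Theorem~\ref{thm:A} can always be taken invariant. The proof of Theorem~\ref{thm:A} also gives a one-sided statement.

\begin{maincorollary}\label{cor:forward}
A diffeomorphism in $\cG$ is forward sensitive if and only if it has no sinks.
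\end{maincorollary}

\subsection*{$C^0$-centralizers}
Let $Z^0(f)$ be the group of homeomorphisms commuting with $f$. It is discrete exactly when conjugacies from $f$ are locally unique \cite[Theorem 2]{RV}. Walters \cite{Wa} proved that it is discrete if $f$ is expansive. We obtain a partial converse.

\begin{maincorollary}\label{cor:central}
If $f$ belongs to $\cG$ or is Axiom A, and $Z^0(f)$ is discrete, then $f$ is densely expansive.
\end{maincorollary}

\section{Dense expansiveness for Axiom A diffeomorphisms}\label{sec:dense}

We begin with the implications that hold in general. The use of Mycielski's theorem is borrowed from the theory of scrambled sets (see \cite{BGKM}). Put
\[
Y_k(\vep)=\{x:\ \sup\nolimits_{n\in\Z} d(f^nx,f^{n+k}x)>\vep\}.
\]

\begin{lemma}\label{le:general}
For every diffeomorphism, $(2)\Leftrightarrow(3)\Rightarrow(1)$. If {\rm(3)} holds, there is a set of expansiveness that is uncountable in every non-empty open set. It can be taken invariant if, for some $\vep>0$, all the sets $Y_k(\vep)$, $k\ge1$, are dense.
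\end{lemma}

\begin{proof}
If the basins of a sink and of a source meet, their intersection contains a ball whose iterates have diameters tending to $0$ as $n\to\pm\infty$. Shrinking the ball makes all these diameters as small as we wish. Thus $(3)\Rightarrow(1)$. Every non-empty open set contains two points of a given dense set, so $(2)\Rightarrow(3)$.

Suppose that $2\vep$ is a constant of sensitivity. The open set
\[
\mathcal R=\{(x,y):\sup\nolimits_n d(f^nx,f^ny)>\vep\}
\]
is dense. Indeed, any non-empty open set contains two points that are more than $2\vep$ apart at some time, and at that time any given $y$ is more than $\vep$ away from one of them. Mycielski's theorem gives (2), with a set of the required size.

For the last assertion we may use the same $\vep$. Let $Y=\bigcap_kY_k(\vep)$, a residual set, and apply Mycielski's theorem to $(Y\times Y)\cap\bigcap_{k\in\Z}(id\times f^k)(\mathcal R)$. The union of the iterates of the resulting set is a set of expansiveness.
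\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Assume (1). Choose $\vep$ so that $2\vep$ is an expansiveness constant on $\Omega(f)$ and a size of local invariant manifolds. Recall that every point lies in $W^s(y)$ for some $y\in\Omega(f)$ (see \cite{Sh}).

Let $U$ be open and $x\in U$. Replacing $f$ by $f^{-1}$ if necessary, $x$ is not in the basin of a sink, so $x\in W^s(y)$ with $E^u_y\ne0$. If all iterates of $U$ had diameter at most $\vep$, then for large $n$ the open set $f^n(U)$ would lie in $W^s_{2\vep}(f^ny)$, which has positive codimension. This proves (3).

Suppose now that a non-empty open set $U$ misses $Y_k(\vep)$. By expansiveness on $\Omega(f)$, the $\omega$-limit set of each point of $U$ consists of fixed points of $f^k$. These are finitely many, and their stable manifolds are meager except for sinks. So the basins of sinks contain an open and dense subset of $U$. The same holds for sources, contradicting (1). Lemma~\ref{le:general} completes the proof.
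\end{proof}

\section{Leading an open set to a periodic orbit}\label{sec:closing}

This section proves the auxiliary step mentioned in the introduction.

\begin{proposition}\label{prop:closing}
Suppose that all periodic orbits of $f\in\Diff$ are hyperbolic, and let $U$ be a non-empty open set. Then $f$ is $C^1$-approximated by diffeomorphisms having a hyperbolic periodic orbit whose stable manifold meets $U$.
\end{proposition}

We shall close a segment of orbit in the $\omega$-limit set of a point $x\in U$. This disturbs the orbit of $x$, but only when it is very near the new periodic orbit. From there we steer it into the stable manifold. The segment must be selected so that its points leave enough room for the steering.

\subsection{Reductions}\label{ss:red}
If $U$ meets $\Omega(f)$, Pugh's closing lemma \cite{Pu} suffices. Otherwise fix $x\in U$ and a minimal set $K\subset\omega(x)$, and note that $x\notin K$. If $K$ is periodic and $x\notin W^s(K)$, then $\omega(x)$ contains a point of $W^s(K)\setminus K$. Theorem~\ref{thm:connect}, with one small tower at this point, then concludes the proof. So we assume that $K$ is infinite. We write $A^n=Df^n$.

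Among the dominated splittings $T_KM=E^{cs}\oplus E^{uu}$ with $E^{uu}$ uniformly expanded, possibly zero, take the one with $E^{uu}$ largest. As $K$ is infinite, $E^{cs}\neq0$. By maximality, the last bundle $G$ of the finest dominated splitting of $E^{cs}$ is not uniformly expanded. Hence some ergodic measure $\nu$ on $K$ has a non-positive exponent along $G$ (see \cite{Cao}). Its support is $K$. Let $\lambda\le0$ be its largest non-positive exponent.

Use an adapted metric, and let $L\ge2$ be a Lipschitz constant for $f^{\pm1}$. Near $K$ there is an invariant cone field around $E^{uu}$ whose vectors are expanded by a factor $\mu>1$. A \emph{$u$-disc} is a $C^1$ disc of dimension $\dim E^{uu}$ tangent to these cones, and its radius is measured intrinsically. If $E^{uu}=0$, it is a point. By transversality there is $C_0\ge1$ such that:
\begin{itemize}
\item[(T)] given $b>0$, if $o$ is close enough to $y\in K$ and $s$ is small enough, then every $u$-disc of radius $b$ centered in $B(o,s)$ contains a point $o+v$ with $v\in E^{cs}_y$ and $|v|\le C_0s$.
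\end{itemize}

Fix $\zeta>0$, and let $N,\Gamma,r_0$ be given by Theorem~\ref{thm:connect}. Constants implicit in $O(\cdot)$ depend only on $M,L,N,\Gamma$. Fix $\delta>0$, small in terms of these and of $\zeta$.

\subsection{Steering tangent vectors}
A \emph{$\delta$-chain} is a sequence of non-zero vectors $v_j\in T_{f^jy}M$ with $|v_{j+1}-Av_j|\le\delta|Av_j|$. For non-zero $u,v\in T_yM$, write $v\to_nu$ if there is a $\delta$-chain with $v_0=v$ and $v_n\in\mathbb RA^nu$. The next two lemmas adapt the interchange of Oseledets directions of Ma\~n\'e and Bochi--Viana \cite{BV}.

\begin{lemma}\label{le:switch}
There are $\kappa>0$ and $n_0$ such that $v\to_nu$ whenever $n\ge n_0$ and $u,v$ are unit vectors with $|A^nu|\ge e^{-\kappa n}|A^nv|$.
\end{lemma}

\begin{proof}
If for some $1\le j\le n$ the sine of the angle between $A^jv$ and $A^ju$ is at most $\delta$, replace $A^jv$ by its orthogonal projection on $\mathbb RA^ju$. Otherwise,
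\[
|A^j(v+tu)|\ge\delta|t|\,|A^ju|\qquad(t\in\mathbb R,\ 1\le j\le n).
\]
Put $t_j=\delta L^{-2}(1+\delta^2)^{j-1}$. Then $v_0=v$ and $v_j=A^j(v+t_ju)$, $1\le j<n$, form a $\delta$-chain. We may append $v_n=t_{n-1}A^nu$ provided that $|A^nv|\le\delta^2t_{n-1}|A^nu|$. This holds if $e^{2\kappa}=1+\delta^2$ and $n_0$ is large.
\end{proof}

\begin{lemma}\label{le:steer}
For $\nu$-almost every $y$ and any non-zero $u$ in the Oseledets space of $\lambda$ at $y$, there is $n$ such that $v\to_nu$ for all non-zero $v\in E^{cs}_y$.
\end{lemma}

\begin{proof}
For an exponent $\chi$ along $E^{cs}$, let $E^{<\chi}$, $E^{\le\chi}$, $E^{\ge\chi}$ be the corresponding sums of Oseledets spaces inside $E^{cs}$. By Lemma~\ref{le:switch}, at almost every point and for all large $n$,
\begin{equation}\label{eq:up}
v\to_nw\quad\text{for all non-zero }v\in E^{\le\chi},\ w\in E^{\ge\chi}.
\end{equation}
If $\chi>0$, then $E^{<\chi}\oplus E^{\ge\chi}$ splits $G$ non-trivially, so it is not dominated on any invariant set of full measure. Fix $l\ge n_0$ with $e^{-\kappa l}\le\frac12$. On a set of positive measure there are unit vectors $w\in E^{\ge\chi}$ and $w'\in E^{<\chi}$ with $|A^lw'|\ge\frac12|A^lw|$, and then $w\to_lw'$. Almost every orbit visits this set at arbitrarily large times. Together with \eqref{eq:up}, this leads every non-zero vector of $E^{\le\chi}_y$ into $E^{<\chi}$ by a $\delta$-chain whose length depends only on $y$. Do this for the positive exponents in decreasing order, and then use \eqref{eq:up} with $\chi=\lambda$.
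\end{proof}

We now fix the remaining constants. Define $c>0$ by $e^{-2c}=1-\delta$, and choose $\chi_0>0$ so that all negative exponents of $\nu$ are less than $-\chi_0$. Put
\[
\beta=\lambda-2c,\qquad \eta=\tfrac1{10}\min\{c,\chi_0\},\qquad \theta=\frac{\eta}{\eta+\log L}.
\]
Choose an integer $\ell$, and define $\alpha$, by
\begin{equation}\label{eq:ell}
4\cdot13^m(1+\log_24\ell)<\theta(\ell-7^m),\qquad \alpha=1/(4\ell).
\end{equation}
Let $TM=E^-\oplus E^+$ be the Oseledets splitting into negative and non-negative exponents, and write $w=w^-+w^+$ accordingly. There are a Borel set $P\subset K$ of positive measure and constants $C_1\ge1$ and $n_1$ such that every $y\in P$ has the following properties.
\begin{itemize}
\item[(P1)] There is $u\in E^{cs}_y$ such that each non-zero $v\in E^{cs}_y$ starts an infinite $2\delta$-chain with $v_j\in\mathbb RA^ju$ for $j\ge n_1$, and
\[
C_1^{-1}e^{(\beta-\eta)j}|v|\le|v_j|\le C_1e^{(\beta+\eta)j}|v|\le C_1e^{-cj}|v|\qquad(j\ge0).
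\]
\item[(P2)] $|A^jw|\ge C_1^{-1}e^{-\eta j}|w^+|$ for all $w\in T_yM$ and $j\ge0$.
\end{itemize}
For (P1), prolong the chain of Lemma~\ref{le:steer} by applying $A$, and multiply its $j$-th term by $(1-\delta)^j$. Property (P2) follows from the Oseledets theorem, since the angle between $E^-$ and $E^+$ decays subexponentially along orbits.

\subsection{A norm adapted to the closing}
The following is a version of the algebraic lemma of Pugh \cite{Pu}. We prove it by the matrix scaling of Tyler \cite{Ty} and Forster \cite{Fo}.

\begin{lemma}\label{le:pugh}
Let $|\cdot|_1,\dots,|\cdot|_n$ be Euclidean norms on $\mathbb R^q$. There is a Euclidean norm $|\cdot|_X$ such that, with $\iota_i=\min\{|w|_i:|w|_X=1\}$, every $w$ can be written as $w_1+\dots+w_n$ with
\[
|w_i|_i\le\tfrac qn\,\iota_i|w|_X,\qquad |w_i+\dots+w_n|_X\le|w|_X\qquad(1\le i\le n).
\]
\end{lemma}

\begin{proof}
Write $|w|_i^2=w^TS_i^{-1}w$. The function $\sum_i\log\tr(S_iX)$ tends to infinity with $\|X\|$ on the positive definite matrices of determinant one, so it has a minimum $X$ there. Put $|w|_X^2=w^TXw$ and $Q_i=S_iX$. The Lagrange condition reads $\sum_iQ_i/\tr Q_i=\frac nqI$.

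For the inner product defined by $X$, each $Q_i$ is positive and self-adjoint, and $|w|_i^2=\langle Q_i^{-1}w,w\rangle_X$. Hence $\iota_i^{-2}=\|Q_i\|_X\le\tr Q_i$. Take $w_i=\frac qnQ_iw/\tr Q_i$. Then
\[
|w_i|_i^2=\Big(\frac qn\Big)^2\frac{\langle Q_iw,w\rangle_X}{(\tr Q_i)^2}\le\Big(\frac qn\Big)^2\iota_i^2|w|_X^2 .
\]
Each partial sum is the image of $w$ by a self-adjoint operator between $0$ and $I$.
\end{proof}

Put $C_2=100C_0C_1$. In the next lemma, up to a common scale, $s_i$ will be the radius of a ball where we perturb and $R_j$ the room available at time $j$.

\begin{lemma}\label{le:norm}
For $\nu$-almost every $y$ there are times $0<k_1<\dots<k_{n+1}=H$, at least $N+2$ apart and with $f^{k_i}y\in P$, numbers $s_1,\dots,s_{n+1}>0$, and a Euclidean norm $\|\cdot\|\le|\cdot|$ on $T_yM$, with the following properties. Set
\[
R_j=\tfrac\alpha2\min\{|A^jw|:\|w\|=1\}\quad(0\le j<H),\qquad R_j=\tfrac15e^{-\eta j}\quad(j\ge H).
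\]
\begin{itemize}
\item[(a)] $C_2s_ie^{-c(j-k_i)}\le R_j$ for all $i$ and all $j\ge k_i$.
\item[(b)] Every $w\in T_yM$ can be written as $w_1+\dots+w_{n+1}$ with $|A^{k_i}w_i|\le\delta s_i\|w\|$ and $\|w_i+\dots+w_{n+1}\|\le\|w\|$ for all $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sigma=\alpha/(4C_1C_2)$ and $n\ge m/(\delta\sigma)$, and choose suitably spaced visits $k_1,\dots,k_n$ to $P$. Apply Lemma~\ref{le:pugh} on $E^+_y$ to the norms $|A^{k_i}\cdot|$. Rescale $X$ so that $|w^+|_X\le|w|/2$ on $T_yM$, and put $s_i=\sigma\iota_i$. (If $E^+=0$, take $n=0$.) The usual tempered estimates give $C(y)$ such that
\begin{equation}\label{eq:pesin}
|A^Hw^-|\le C(y)e^{\eta H-\chi_0(H-j)}|A^jw|\qquad\text{for all }0\le j\le H\text{ and }w\in T_yM.
\end{equation}
For a large time $H$ of visit to $P$, define
\[
\|w\|^2=|w^+|_X^2+e^{4\eta H}|A^Hw^-|^2,\qquad s_{n+1}=e^{-2\eta H}/\delta .
\]
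By \eqref{eq:pesin} with $j=0$, we have $\|\cdot\|\le|\cdot|$. Item (b) follows by decomposing $w^+$ as in Lemma~\ref{le:pugh} and taking $w_{n+1}=w^-$.

As $c>\eta$, item (a) for $j\ge H$ reduces to the case $j=H$, which holds for large $H$. Let $k_i\le j<H$ and $\|w\|=1$. If $|w^+|_X\ge\frac12$, then (P2) at $f^{k_i}y$ gives
\[
\tfrac\alpha2|A^jw|\ge\tfrac{\alpha}{4C_1}\iota_ie^{-\eta(j-k_i)}\ge C_2s_ie^{-c(j-k_i)}.
\]
Otherwise $|A^Hw^-|\ge\frac12e^{-2\eta H}$, and \eqref{eq:pesin} gives
\[
2C(y)|A^jw|\ge e^{-3\eta H+10\eta(H-j)}\ge e^{7\eta H}e^{-cj}.
\]
This suffices for large $H$, because $s_i$ and $k_i$ do not depend on $H$ when $i\le n$.
\end{proof}

We make these data locally constant. In a small exponential chart centered at such a point $y$, writing $\bar A^j=Df^j(y)$, we have
\begin{equation}\label{eq:chart}
\tfrac12|\bar A^j(a-b)|\le d(f^ja,f^jb)\le2|\bar A^j(a-b)|\qquad(0\le j\le H).
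\end{equation}
There are countably many possible lists $(k_i)$, and the points with a given list are covered by countably many of their charts. So we can choose finitely many disjoint compact sets $W\subset K$, of total measure greater than $1-\theta/2$, with disjoint open neighborhoods $\widehat W$, as follows. Each $\widehat W$ lies in one such chart and inherits the data of its center, and $f^{k_i}(W)\subset P$ for all $i$.

\subsection{Selection of a segment of orbit}
As in Ma\~n\'e's ergodic closing lemma \cite{Ma82}, the segment is found by a measure estimate. We write $y_j=f^jy$.

\begin{lemma}\label{le:select}
For arbitrarily small $r>0$ there are a set $W$, a point $y\in W$ and $\tau\ge1$ such that:
\begin{itemize}
\item[(i)] $y_\tau\in\widehat W$ and $\|y_\tau-y\|=r$, while $\|y_t-y\|\ge(1+\alpha)r$ whenever $0<t<\tau$ and $y_t\in\widehat W$;
\item[(ii)] $d(y_i,y_j)\ge\frac r4e^{-\eta i}$ for $0\le i<j\le\tau$.
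\end{itemize}
\end{lemma}

\begin{proof}
Let $D_T(y)=\min_{1\le t\le T}d(y,y_t)$. This function is positive and continuous on $K$, and by Dini's theorem it tends to $0$ uniformly as $T\to\infty$. Fix a large $T$.

We first make an argument of Pliss type. Put $\varphi=\log D_T$, $\psi=\inf_{k\ge0}(\varphi\circ f^k+\eta k)$ and $Q=\{\psi=\varphi\}$. Off $Q$ we have $\psi\circ f-\psi=-\eta$. On $Q$ we have $\psi\circ f-\psi\le\varphi\circ f-\varphi\le\log L$. Since $\psi$ is bounded, integration gives $\nu(Q)\ge\theta$. Note that $D_T(y_i)\ge e^{-\eta i}D_T(y)$ for $y\in Q$ and $i\ge0$.

For $y\in W$, call \emph{returns} the points $y_t\in\widehat W$ with $1\le t\le T$. Distances in $\widehat W$ are now measured with $\|\cdot\|$. Let $\rho(y)$ be the least distance from $y$ to a return. By \eqref{eq:chart}, $\rho\le2D_T$ for large $T$. Call $y$ \emph{bad} if (i) holds for no $\tau\le T$ and $r\le2\rho(y)$. A point of $Q\cap W$ that is not bad satisfies (i) and (ii), with $r\le4D_T(y)$. So it is enough to show that the bad points have measure at most $\theta/2$.

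Let $y$ be bad and $\rho=\rho(y)$. Each return at distance $r\le2\rho$ is preceded by one at distance less than $(1+\alpha)r$. Going back in time from a closest return, the distance must therefore pass $2\rho$, and until then it increases by steps smaller than $2\alpha\rho$. So it visits each interval $[\rho+4i\alpha\rho,\rho+(4i+2)\alpha\rho]$, $0\le i<\ell$. This gives $\ell$ returns within $2\rho$ of $y$, pairwise at least $2\alpha\rho$ apart.

Fix $z\in K$ and let $\cX=\{f^tz:0\le t<2T\}\cap\widehat W$. Order $\cX$ so that each point is as far as possible from the set of its predecessors. Let $b(p)$ be this distance, with $b=\infty$ for the first point. Then $\cN_s=\{b\ge s\}$ is $s$-separated, and every point of $\cX$ is at distance less than $s$ from it.

Suppose that $y=f^tz\in W$ is bad, with $0\le t<T$. The ball of radius $3\rho$ around $y$ contains at least $\ell$ points of $\cN_{\alpha\rho}$ and, by volume, at most $7^m$ points of $\cN_\rho$. Hence at least $\ell-7^m$ points $p\in\cX$ satisfy
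\begin{equation}\label{eq:charge}
\|p-y\|\le3\rho(y),\qquad b(p)<\rho(y)\le4\ell\,b(p).
\end{equation}
Conversely, fix $p$. The possible values of $\rho(y)$ in \eqref{eq:charge} are covered by at most $1+\log_24\ell$ intervals $[s,2s]$. The points $y$ corresponding to one interval lie within $6s$ of $p$. They are $s$-separated, because of any two of them one is a return of the other. So there are at most $13^m$ of them. By \eqref{eq:ell}, the number of bad points $f^tz\in W$ with $0\le t<T$ is at most $\frac\theta4\#\cX$. Summing over the sets $W$ gives at most $\theta T/2$. Integration in $z$ ends the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:closing}}
Take $W,y,\tau,r$ from Lemma~\ref{le:select}, with $r$ as small as needed. The data attached to $W$ range over a finite set, and $\tau\to\infty$ as $r\to0$, since $K$ has no periodic points.

\smallskip\noindent\emph{First part: closing the segment.}
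Decompose $w=y_\tau-y$ as in Lemma~\ref{le:norm}(b). In the chart, put $a_i=y+w_i+\dots+w_{n+1}$ for $1\le i\le n+2$. Thus $a_1=y_\tau$, $a_{n+2}=y$ and $\|a_i-y\|\le r$. With $k_0=-1$ and $k_{n+2}=\tau-1$, define
\[
o_j=f^j(a_i)\quad\text{for }k_{i-1}<j\le k_i,
\]
and extend this sequence with period $\tau$. For $0\le j<\tau$ we have $f(o_j)=o_{j+1}$, except possibly at $j=k_i$ with $1\le i\le n+1$, where $d(o_j,f^{-1}o_{j+1})\le2\delta s_ir$. We claim that
\begin{equation}\label{eq:room}
d(o_i,o_j)\ge rR_j\qquad\text{for distinct }i,j\in[0,\tau).
\end{equation}

When $i$ and $j$ are bounded independently of $r$, this is clear because $K$ has no periodic points. Suppose that $j\le H<i$, so that $o_i=f^j(y_{i-j})$. If $y_{i-j}\notin\widehat W$, the distance is bounded below independently of $r$. Otherwise (i) and \eqref{eq:chart} give
\[
d(o_i,o_j)\ge\tfrac{\alpha r}2\min\{|\bar A^jw|:\|w\|=1\}.
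\]
This settles $j<H$. It also shows that $d(o_i,o_j)/r$ is bounded below when one index is at most $H$ and the other is not. Since $R_j\to0$, the case $i\le H<j$ follows. For $i,j>H$ use (ii). For $j=H<i$ use (ii) and the bound $d(o_H,y_H)\le2\delta s_{n+1}r\le\frac r{20}e^{-\eta H}$. The claim is proved.

So the balls $B(o_j,rR_j/3)$, $0\le j<\tau$, are pairwise disjoint. By Lemma~\ref{le:norm}(a), the one of index $k_i$ contains $\cB_i=B(o_{k_i},s_ir)$. Precomposing $f$ with a diffeomorphism supported in $\cB_1\cup\dots\cup\cB_{n+1}$, we get $f_1$, $O(\delta)$-close to $f$, for which $\cO=\{o_j\}$ is a periodic orbit. The center of $\cB_1$ lies in $K$, so the $f$-orbit $x_t=f^tx$, $t\ge0$, meets $\cB_1$.

\smallskip\noindent\emph{Second part: reaching the periodic orbit along $E^{cs}$.}
Fix a small neighborhood $V$ of $K$ and then a small $r_1\le r_0$, both independent of $r$. We require that each ball $B(p,r_1)$, $p\in V$, lies in the domain of the cone field and is the core of a tower not containing $x$. We also require that these towers stay a definite distance from $K$ when $p\notin f(V)$.

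For each $t\geq 0$ with $x_t\in V$, define a $u$-disc $\Delta_t$ of radius $r_1$ centered at $x_t$. If $t$ is an \emph{entry time}, that is, $x_{t-1}\notin V$, choose it arbitrarily. Otherwise take it inside $f(\Delta_{t-1})$. Let $t$ be the first time at which $\Delta_t$ meets some ball $\cB_i$, and put $k=k_i$. Let $t'\le t$ be the last entry time. Since $\Delta_{t'}$ is far from $K$, we have $t'<t$.

The set $f(\Delta_{t-1})$ contains a $u$-disc of radius $(\mu-1)r_1$ centered in $\cB_i$. By (T), it contains a point
\[
z=o_k+v,\qquad v\in E^{cs}_{y_k},\quad|v|\le C_0s_ir .
\]
We have $f^{-j}z\in\Delta_{t-j}$ for $1\le j\le t-t'$. By the choice of $t$, all terms but the last of
\begin{equation}\label{eq:in}
x_0,\dots,x_{t'-1},\ f^{t'-t}z,\dots,f^{-1}z,\ z
\end{equation}
avoid the balls $\cB_1,\dots,\cB_{n+1}$. So \eqref{eq:in} is an orbit of $f_1$, except for one jump inside the core $B(x_{t'},r_1)$. Its two pieces start far from $K$, so it misses $\cO$. In particular $v\ne0$.

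\smallskip\noindent\emph{Third part: a pseudo-orbit converging to $\cO$.}
We define vectors $v_j\in T_{o_j}M\simeq T_{y_{j\bmod\tau}}M$ for $j\ge k$. Start with $v_k=v$ and follow the chain given by (P1) at $y_k\in P$ until time $\tau$. There, replace the vector, which lies in $E^{cs}_{y_\tau}$, by its orthogonal projection on $E^{cs}_{y}$. The relative error tends to $0$ with $r$. Then apply $A$ until time $\tau+k_1$. This completes the first turn. Each later turn is built in the same way, starting at $y_{k_1}\in P$.

All turns after the first end on the same line. We may therefore take the turns from the third on to be multiples of each other, so that $v_{j+\tau}$ is a fixed multiple of $v_j$ for all large $j$. On each turn the bounds in (P1) hold with a constant independent of $r$. Comparing $v_j$ and $v_{j+\tau}$ with the vector at the end of the turn containing $j$, we find $C$ independent of $r$ such that, for small $r$,
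\begin{equation}\label{eq:gap}
|v_{j+\tau}|\le Ce^{(\beta+3\eta)\tau}|v_j|\le|v_j|/100\qquad(j\ge k).
\end{equation}
Moreover,
\begin{equation}\label{eq:fit}
|v_j|\le rR_{j\bmod\tau}/100\qquad(j\ge k).
\end{equation}
For $j<\tau$ this follows from (P1) and Lemma~\ref{le:norm}(a). For $\tau\le j<\tau+k$ it holds because $|v_j|/r$ is at most a constant times $e^{-c\tau}$. For larger $j$ use \eqref{eq:gap}.

Put $z_j=o_j+v_j$ and $Z_j=B(z_j,|v_j|/4)$. By \eqref{eq:room}, \eqref{eq:gap} and \eqref{eq:fit}, the balls $Z_j$ are pairwise disjoint and miss $\cO$. Also $f_1=f$ on $Z_j$, unless $j$ is congruent to one of $k_1,\dots,k_{n+1}$ modulo $\tau$. Near $o_j$ the derivative of $f_1$ is $O(\delta)$-close to $Df(y_{j\bmod\tau})$, so
\begin{equation}\label{eq:pseudo}
d(f_1z_j,z_{j+1})=O(\delta)|v_j|,\qquad (2L)^{-1}\le|v_{j+1}|/|v_j|\le2L .
\end{equation}

\smallskip\noindent\emph{Fourth part: realizing the pseudo-orbit.}
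Take a large $J\equiv k_1+1\pmod\tau$. The balls $B(o_j,|v_j|/2)$, $J-\tau\le j<J$, miss the finite set \eqref{eq:in} and all the balls $Z_i$ with $i<J$. For these $j$, choose linear maps $B_j$, $O(\delta)$-close to $Df_1(o_j)$, with $B_jv_j=v_{j+1}$. Their product preserves and contracts the line of $v_J$. Composing $B_{J-1}$ with a slight homothety of $v_J^\perp$, we make this product hyperbolic. A cut-off in those balls, as in Franks' lemma \cite{Fr}, gives a diffeomorphism $h$, $O(\delta)$-close to $f_1$, with
\[
h(o_j+w)=o_{j+1}+B_jw\qquad\text{for }|w|\le|v_j|/4,\quad J-\tau\le j<J.
\]
By \eqref{eq:gap}, $h(z_j)=z_{j+1}$ for all $j\ge J$. So $z_J$ lies in the stable manifold of the hyperbolic orbit $\cO$ of $h$.

Choose times $k+1=t_0<\dots<t_l=J$, with gaps between $N+2$ and $2N+3$, that include all times in this range congruent to one of $k_1+1,\dots,k_{n+1}+1$. Then $h=f$ on $Z_j$ whenever $t_a\le j\le t_a+N$ and $a<l$. Put $z'_a=f_1^{\,t_a-t_{a+1}}(z_{t_{a+1}})$. By \eqref{eq:pseudo}, the $f_1$-orbit from $z'_a$ to $z_{t_{a+1}}$ stays within $O(\delta)|v_j|$ of the corresponding points $z_j$. It lies in the balls $Z_j$, so it is also an orbit of $h$.

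Take a ball of radius $O(\delta)|v_{t_a}|$ centered at $z_{t_a}$ that contains $z'_a$ and, if $a=0$, also $h(z)$. Since $\delta$ is small, \eqref{eq:pseudo} shows that it is the core of a tower whose levels lie in $Z_{t_a},\dots,Z_{t_a+N}$. These towers and the one at $x_{t'}$ are pairwise disjoint, and $h=f$ on them. They miss $x$, $\cO$ and the points $z_j$, $j\ge J$.

The sequence \eqref{eq:in}, followed by the orbit segments starting at $z'_0,\dots,z'_{l-1}$, goes from $x$ to $z_J$ and jumps only inside the cores. Theorem~\ref{thm:connect} gives a diffeomorphism, $(\zeta+O(\delta))$-close to $f$, under which $x$ reaches $z_J$ and then converges to $\cO$. \qed

\section{Sensitivity for generic diffeomorphisms}\label{sec:generic}

Let $\cS\subset\Diff$ be the open set of diffeomorphisms for which the basin of a sink meets the basin of a source.

\subsection{Periodic orbits approached by small open sets}
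Call a hyperbolic periodic orbit $\gamma$ \emph{$\vep$-thin} if $W^s(\gamma)$ meets an open set all of whose forward iterates have diameter at most $\vep$.

\begin{lemma}\label{le:volume}
Let $\gamma_n$ be $\vep_n$-thin, with $\vep_n\to0$ and $\gamma_n\to\Lambda$. Let $T_\Lambda M=E\oplus F$ be dominated, with $q=\dim F\ge1$. Then the sum $\Sigma_n$ of the $q$ largest exponents of $\gamma_n$ satisfies $\limsup\Sigma_n\le0$.
\end{lemma}

\begin{proof}
Use an adapted metric and extend $E$ and $F$ continuously. Given $a>0$, the cone field $\{|v_E|\le a|v_F|\}$ is strictly invariant near $\Lambda$. Since $\gamma_n$ is thin, there are $p\in\gamma_n$ and a non-empty open set $U$ with $f^j(U)\subset B(f^jp,2\vep_n)$ for all $j\ge0$. In exponential charts on these balls, $f$ differs from $Df(f^jp)$ by a map whose Lipschitz constant tends to $0$ as $n\to\infty$.

Take a flat $q$-disc $\Delta\subset U$ parallel to $F_p$. For large $n$, by induction on $j$, the difference of any two points of $f^j(\Delta)$ lies in the cone at $f^jp$. So $f^j(\Delta)$ is an $a$-Lipschitz graph over a bounded subset of $F$, and its volume is bounded independently of $j$. Both its tangent spaces and the invariant continuation of $F$ over $\gamma_n$ lie in the cones. Given $\xi>0$, if $a$ is small and $n$ is large, the Jacobians of $f$ along these spaces differ by a factor of at most $e^\xi$. The volume of $f^j(\Delta)$ thus has exponential growth rate at least $\Sigma_n-\xi$. Hence $\Sigma_n\le\xi$.
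\end{proof}

\begin{lemma}\label{le:sink}
Suppose that all periodic orbits of $f$ are hyperbolic. For every $\zeta>0$ there is $\vep>0$ such that each $\vep$-thin orbit $\gamma$ has the following properties.
\begin{itemize}
\item[(a)] Some $\zeta$-path over $\gamma$ ends at a cocycle with only negative exponents. If $\gamma$ is a saddle of stable dimension $i$, this path has an $i$-strong stable direction at all times.
\item[(b)] If $\gamma$ is also $\vep$-thin for $f^{-1}$, then $f$ is at distance less than $\zeta$ from $\cS$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to consider $\vep_n$-thin orbits $\gamma_n\to\Lambda$, with $\vep_n\to0$, and to prove the conclusions along a subsequence. If the periods are bounded, we may assume that $\gamma_n$ is constant. Lemma~\ref{le:volume}, applied to its hyperbolic splitting, shows that it is a sink. Then (a) is trivial. In the situation of (b) it would also be a source, which is impossible. So assume that the periods tend to infinity. Let $F$ be the last bundle of the finest dominated splitting of $\Lambda$, and $q=\dim F$.

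(a) Fix $\xi>0$ much smaller than $\zeta$. For large $n$ we have $\Sigma_n<\xi$. Among the $q$ largest exponents, let the positive ones have sum $\Sigma^+$ and the negative ones sum $-\Sigma^-$. If either sum is zero, all exponents are already less than $\xi$. Otherwise, take $t$ slightly smaller than $\min\{\Sigma^+,\Sigma^-\}$. Multiply these positive exponents by $1-t/\Sigma^+$ and these negative ones by $1-t/\Sigma^-$. The new list is ordered, has the same signs and the same sum, and its partial sums have not decreased. Its terms are at most $\Sigma^+-t<2\xi$.

In both cases, by Theorem~\ref{thm:BB}, a $\zeta/2$-path of hyperbolic cocycles leads to exponents less than $2\xi$. Continue it by multiplying all the maps by $e^{-s}$, $0\le s\le2\xi$. The former stable space remains a strong stable direction, and the final exponents are negative.

(b) Apply Lemma~\ref{le:volume} to $f$ and to $f^{-1}$. The mean exponent of $\gamma_n$ is at most $o(1)$ on the last bundle and at least $-o(1)$ on the first. If these bundles were distinct, domination would force a uniform gap between the two means. So $F=T_\Lambda M$ and the mean exponent tends to $0$. By Theorem~\ref{thm:BB} and a homothety, a small perturbation of the cocycle has all exponents zero. A further arbitrarily small perturbation makes the eigenvalues at the period distinct roots of unity.

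By Franks' lemma we realize this cocycle by a diffeomorphism $g$ that is linear near $\gamma_n$. Some power of $g$ is then the identity on an open set. Around a point of this set with largest period $l$, take a ball $B$ such that $B,\dots,g^{l-1}(B)$ are disjoint and $g^l=id$ on $B$. Choose a vector field supported in $B$ having an orbit from a hyperbolic source to a hyperbolic sink. The composition of $g$ with its flow for a short time belongs to $\cS$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Let $\cG$ be the set of diffeomorphisms $f$ such that:
\begin{itemize}
\item[(G1)] all periodic orbits are hyperbolic, and they are dense in the chain recurrent set;
\item[(G2)] every non-empty open set meets the stable manifold of some periodic orbit and the unstable manifold of some periodic orbit;
\item[(G3)] $f$ is neither in the boundary of $\cS$ nor in that of the open set of diffeomorphisms having a sink.
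\end{itemize}
Property (G1) is generic by the Kupka--Smale theorem and \cite{Pu,BC}, and (G3) holds on an open and dense set. For a fixed open set $U$, the property in Proposition~\ref{prop:closing} is open, and it is dense by that proposition and the Kupka--Smale theorem. Using a countable basis of $M$, and passing to inverses, we see that (G2) is generic. So $\cG$ is residual.

By Lemma~\ref{le:general}, only $(1)\Rightarrow(3)$ remains. Let $f\in\cG$ satisfy (1). By (G3), its distance to $\cS$ exceeds $2\zeta$ for some $\zeta>0$. Let $\vep$ be given by Lemma~\ref{le:sink} for both $f$ and $f^{-1}$. Suppose that all iterates of some non-empty open set $U$ have diameter at most $\vep$.

By Lemma~\ref{le:sink}(b), $U$ contains no periodic point, so it misses the chain recurrent set. By Conley's theorem \cite{Co} there is a continuous function $\Phi$ with $\Phi\circ f\le\Phi$, and with strict inequality on $U$. After shrinking $U$, there is a number $a$ with
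\[
\sup\nolimits_{f(U)}\Phi<a<\inf\nolimits_U\Phi .
\]

By (G2), some $x\in U$ lies in the stable manifold of a periodic orbit $\gamma$. This orbit is $\vep$-thin and lies in $\{\Phi<a\}$. Lemma~\ref{le:sink}(a) and Theorem~\ref{thm:G} give a $\zeta$-perturbation $g_1$ of $f$, supported in $\{\Phi<a\}$, for which $\gamma$ is a sink attracting $x$. Let $U'$ be the non-empty open set of points of $U$ attracted to $\gamma$ under $g_1$.

By (G2) again, some $x'\in U'$ lies in the unstable manifold, for $f$, of a periodic orbit $\gamma'$. This orbit is $\vep$-thin for $f^{-1}$. Both $\gamma'$ and the backward orbit of $x'$ lie in $\{\Phi>a\}$, where $g_1=f$. So $x'$ is also in the unstable manifold of $\gamma'$ for $g_1$. The closure of the forward $g_1$-orbit of $x'$ is disjoint from $\gamma'$.

Apply Theorem~\ref{thm:G} to $g_1^{-1}$, with the path that Lemma~\ref{le:sink}(a) provides for $f^{-1}$, in a neighborhood of $\gamma'$ missing that closure. We obtain $g_2$ for which $\gamma'$ is a source, $\gamma$ is a sink, and $x'$ lies in both basins. Then $g_2\in\cS$ is $2\zeta$-close to $f$, a contradiction. \qed

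\subsection{Proofs of the corollaries}
A sink prevents forward sensitivity. Conversely, if $f\in\cG$ is not forward sensitive, then by (G2) it has $\vep$-thin orbits for every $\vep$. By Lemma~\ref{le:sink}(a) and Theorem~\ref{thm:G} it is a limit of diffeomorphisms with sinks, so it has a sink by (G3). This proves Corollary~\ref{cor:forward}.

Suppose that $f$, as in Corollary~\ref{cor:central}, is not densely expansive. Then $f\in\cS$, so there is a ball $B$ with pairwise disjoint iterates whose diameters tend to $0$ as $n\to\pm\infty$. Given a homeomorphism $h$ supported in $B$, define $\hat h$ as $f^nhf^{-n}$ on each $f^n(B)$ and as the identity elsewhere. Because the diameters tend to $0$, $\hat h$ is a homeomorphism, and $\hat h\to id$ as $h\to id$. It commutes with $f$, so $Z^0(f)$ is not discrete. \qed

\section{Some examples}

\begin{example}
An irrational translation of a torus has no periodic orbits, so it satisfies (1). Being an isometry, it is not sensitive. Thus Theorem~\ref{thm:A} does not hold for all diffeomorphisms, or even for all Kupka--Smale ones.
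\end{example}

\begin{example}
The map $f(s,t)=(s+t,t)$ of $\mathbb T^2$ is sensitive, hence densely expansive. For small $\vep$, every dense set contains a point with $0<|t|<\vep$. This point and its image are distinct and stay $\vep$-close forever. So no dense set of expansiveness is invariant, and the invariance in Theorem~\ref{thm:B} does not follow from sensitivity alone.
\end{example}

\begin{example}
As in \cite{RV}, let $f$ be the product of a north--south map of $\mathbb S^1$ and an Anosov map of $\mathbb T^2$. It is structurally stable and satisfies (1). Given $\vep>0$, take an interval $I\subset\mathbb S^1$ whose iterates are all shorter than $\vep$. By the Kuratowski--Ulam theorem, every residual set contains two points of some segment $I\times\{z\}$, and these are never $\vep$ apart. So neither $f$ nor any nearby diffeomorphism has a residual set of expansiveness. The sets in Theorems~\ref{thm:A} and~\ref{thm:B} therefore cannot be taken residual in general.
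\end{example}

\end{document}
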